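\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Rb}{\bar R}
\newcommand{\usum}{\sideset{}{^\circ}\sum}
\DeclareMathOperator{\Var}{Var}

\title{\textbf{Screened correctors and the permeability\\ of a dilute random bed of particles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

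\begin{abstract}
We study Stokes flow through a random bed of fixed particles in $\R^3$ at small volume fraction $\phi$. For spheres, the formal theories of Brinkman (1947) and Childress (1972) predict that the mean drag is the Stokes drag multiplied by
$1+\frac{3}{\sqrt2}\phi^{1/2}+\frac{135}{64}\phi\log\phi+O(\phi)$.
We prove this formula for Poisson beds and for the standard hard-core beds, including equilibrium hard spheres. It is a special case of an expansion of the permeability tensor for particles of arbitrary shape and orientation. The proof uses a corrector made of two screened reflections. The no-slip condition is then restored by a cut-off, whose divergence is repaired cell by cell with Bogovskii's operator.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

A \emph{particle} is a pair $\alpha=(y,K)$, where $y\in\R^3$ is its centre and $K\subset\overline{B}_1$ is a compact set of positive measure. It occupies the set $y+K$. A \emph{bed} is a stationary, locally finite random collection $X$ of particles, and $S(X)$ is the union of the sets they occupy. The slow flow driven through the bed by a constant force $f\in\R^3$ is described by
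\begin{equation}\label{cell}
\left\{
\begin{aligned}
-\Delta v+\nabla p&=f&&\text{in }\R^3\setminus S(X),\\
\nabla\cdot v&=0&&\text{in }\R^3,\\
v&=0&&\text{on }S(X).
\end{aligned}\right.
\end{equation}
This is the cell problem of Darcy's law, and the permeability tensor $A$ is given by $\E v=Af$.

We use the variational definition of $A$; see \cite{BK,RT}. Let $\cH$ be the space of stationary solenoidal random fields $v\in H^1_{\rm loc}(\R^3)^3$ with $\E(|v|^2+|\nabla v|^2)<\infty$. Let $\cH(X)$ consist of those which vanish a.e.\ on $S(X)$. Then $A$ is the symmetric matrix with
\begin{equation}\label{defA}
f\cdot Af=\sup_{v\in\cH(X)}J_f(v),\qquad J_f(v):=2f\cdot\E v-\E|\nabla v|^2 .
\end{equation}
The supremum is the squared norm of the functional $v\mapsto f\cdot\E v$, so it is a quadratic form whenever it is finite. Conditioning $v$ on $X$ does not decrease $J_f$. Hence $A$ depends only on the law of $X$, and we may enlarge the probability space freely.

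Consider unit spheres with number density $n$, and put $\phi=4\pi n/3$. The mean drag on a sphere, divided by the Stokes drag at velocity $\E v$, is $(6\pi nA)^{-1}$. The classical prediction is
\begin{equation}\label{BCHH}
\frac{1}{6\pi n}A^{-1}=\Big(1+\frac{3}{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi\Big)I+O(\phi).
\end{equation}
The square root is due to Brinkman \cite{Br}. The logarithm was found by Childress \cite{Ch}, and again by Howells \cite{Ho} and Hinch \cite{Hi}. These derivations are formal. To our knowledge, neither correction has been proved for any random bed. The purpose of this paper is to prove \eqref{BCHH} and to extend it to general particles.

We make the following assumption on the bed. Fix $M\ge2$ and a probability law $\mu$ for the shape $K$.

\begin{itemize}
\item[(H)] Let $\cP$ be a Poisson process of particles with intensity $\rho\,dy\,\mu(dK)$. Each particle is \emph{flagged} independently with a probability $q\le M\rho$. Let $Z\subset\cP$ consist of the particles which are flagged or have another centre within distance $M$. We assume that $X$ can be realized, jointly stationary with the flagged process, so that
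\[
\cP\setminus Z\subset X\subset\cP .
\]
\end{itemize}
No rule is prescribed for the particles of $Z$. The assumption covers the Poisson bed, Mat\'ern's hard-core beds, random sequential adsorption, and the hard-core Gibbs bed at small activity (see Section \ref{sec:app}). It implies that the number density of $X$ is $n=\rho+O(\rho^2)$.

For $c\in\R^3$, let $U^0_Kc$ minimize $\int_{\R^3}|\nabla v|^2$ among the solenoidal $v\in\dot H^1(\R^3)^3$ with $v=c$ a.e.\ on $K$. The minimum is $c\cdot R_Kc$, where $R_K$ is the Stokes resistance matrix. We have $0<R_K\le 6\pi I$, and $R_K=6\pi I$ for the unit ball. For a unit vector $\nu$ put
\[
P_\nu=I-\nu\otimes\nu,\qquad O_\nu=\frac1{8\pi}(I+\nu\otimes\nu).
\]
We define the symmetric matrices
\begin{equation}\label{coef}
\begin{gathered}
\Rb=\int R_K\,\mu(dK),\qquad
\Gamma=\frac1{16\pi^2}\int_{\mathbb S^2}(P_\nu\Rb P_\nu)^{1/2}\,d\nu,\qquad
\Psi=\int R_K\Gamma R_K\,\mu(dK),\\
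\Theta=\iint\!\int_{\mathbb S^2}R_{K'}O_\nu R_KO_\nu R_{K'}O_\nu R_K\;d\nu\,\mu(dK)\,\mu(dK').
\end{gathered}
\end{equation}

\begin{theorem}[dilute expansion]\label{thm}
There are $\rho_0,C>0$, depending only on $M$ and the least eigenvalue of $\Rb$, with the following property. If $X$ satisfies {\rm(H)} with $0<\rho\le\rho_0$, then $A$ is finite and positive definite, and
\begin{equation}\label{main}
\Big|A^{-1}-\rho\Rb-\rho^{3/2}\Psi-\tfrac12(\rho^2\log\rho)\,\Theta\Big|\le C\rho^2 .
\end{equation}
The same estimate holds with the number density $n$ in place of $\rho$.
\end{theorem}

\begin{corollary}\label{cor}
Formula \eqref{BCHH} holds as $\phi\to0$ for beds of unit spheres satisfying {\rm(H)} with a fixed $M$. In particular, it holds for Poisson spheres and for equilibrium hard spheres.
\end{corollary}

The proof rests on the following approximation of the flow \eqref{cell} with $f=\rho\Rb e$:
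\begin{equation}\label{expan}
v\approx e+\underbrace{u_1+u_2}_{\text{two screened reflections}}-\underbrace{w}_{\text{boundary layer}} .
\end{equation}
Two questions have to be answered in order to justify it.

\begin{itemize}
\item[Q1.] Why may all the later reflections be neglected?

The number of particles within one screening length $\rho^{-1/2}$ tends to infinity as $\rho\to0$. The bed also contains arbitrarily large voids. We make no attempt to sum the series of reflections. Instead we show that the defects of $e+u_1+u_2$ are $O(\rho)$ in the energy norm. They enter \eqref{defA} only through their squares.

\item[Q2.] How can the no-slip condition be restored at a cost $O(\rho^2)$?

Particles may touch, overlap or enclose cavities, and their boundaries are arbitrary. We cut the field off at a fixed distance from each cluster and correct its divergence on small cubes. The cost grows only polynomially with the size of the cluster.
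\end{itemize}

\begin{remark}
The three terms in \eqref{main} are the same for all beds satisfying (H) with the same $\mu$. The formal theories also give a coefficient of $\phi$ in \eqref{BCHH}, which involves the pair distribution and the full two-sphere problem \cite{Ch,KR}. We do not identify that coefficient.
\end{remark}

\subsection{Relation to other works}

Darcy's law for random media was derived by Beliaev and Kozlov \cite{BK}. For periodic arrays, the dilute permeability was computed by Hasimoto \cite{Ha}, and its limit was studied by Allaire \cite{Al}; see \cite{JLP} for quantitative results. The first correction in that case has order $\phi^{1/3}$. Dilute expansions of the effective viscosity of random suspensions are also available \cite{DG}, but those particles are force-free and produce no Brinkman screening. The work on fixed random beds falls into three groups.

\begin{enumerate}
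\item Brinkman \cite{Br} placed one sphere in an effective resistive medium. Childress \cite{Ch}, Howells \cite{Ho}, Hinch \cite{Hi}, and Kim and Russel \cite{KR} added pair interactions, by resumming divergent series or by truncating a hierarchy of averaged equations. We take from these authors the idea of expanding around the Brinkman medium, and the knowledge that the logarithm comes from three interactions within one pair.

\item Rubinstein and Torquato \cite{RT} formulated the variational principles for $A$ and derived rigorous bounds; see also \cite{To}. Their trial fields do not incorporate screening, and their bounds do not detect the term $\phi^{1/2}$. Our two-sided use of \eqref{defA} is a version of the method of Prager and Synge \cite{PS}.

\item The leading term $\rho\Rb$ appears in the homogenization limits of Rubinstein \cite{Ru}, Giunti and H\"ofer \cite{GH}, Carrapatoso and Hillairet \cite{CH}, and Giunti \cite{Gi}. See \cite{HH} for a recent Navier--Stokes result. Clusters of holes are already treated by local divergence corrections in \cite{GH}. The closest result beyond leading order is that of H\"ofer and Jansen \cite{HJ}. Continuing \cite{FOT,Ru}, they identify the Gaussian velocity fluctuations in a sample whose size is comparable to the screening length. Those fluctuations correspond to our $u_1$ and have size $\phi^{1/4}$. The first correction in \eqref{BCHH} has the size of their square.
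\end{enumerate}

Our treatment of the boundary layer comes from Wang, Xu and Zhang \cite{WXZ}, who study error estimates for Darcy's law with memory in periodic media. They cut off an approximate velocity near the boundary and divide the resulting divergence among small cells. They then subtract the cell averages, apply Bogovskii's operator in each cell, and treat the averages separately. We apply this construction around every cluster of the bed.

\subsection{Structure of the paper}

Section \ref{sec:sketch} explains the choice of \eqref{expan} and lists the steps of the proof. Section \ref{sec:corr} constructs the corrector and computes its energy. Section \ref{sec:layer} treats the boundary layer and the particles of $Z$. Theorem \ref{thm} is proved in Section \ref{sec:proof}. Section \ref{sec:app} verifies (H) for the hard-core models.

\subsection{Notations}

\begin{enumerate}
\item \emph{Estimates.} The constants in $\lesssim$ and $O(\cdot)$ depend only on $M$ and the least eigenvalue of $\Rb$. We always assume that $\rho$ is small.

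\item \emph{Functions.} We write $\|\cdot\|_s$ for the norm of $L^s(\R^3)$, and $\hat h(k)=\int e^{-ik\cdot x}h\,dx$. The space $\dot H^1$ consists of the $v\in L^6$ with $\nabla v\in L^2$. We fix an even $\chi\in C_c^\infty(B_1)$ with $\int\chi=1$. For a stationary field $F$ we put $\|F\|=(\E|F|^2)^{1/2}$.

\item \emph{Particles.} We write $\alpha=(y,K)$, $\alpha'=(y',K')$ and $d\alpha=dy\,\mu(dK)$. Where flags matter, $d\alpha$ includes their law. The symbol $\sum^\circ$ denotes a sum restricted to centres in $[0,1)^3$. Thus $\E\sum^\circ$ is a sum per unit volume.

\item \emph{Poisson calculus.} We use the following facts from \cite[Chapters 4, 12 and 18]{LP}. Mecke's formula reads
\begin{equation}\label{mecke}
\E\sum_{\substack{\alpha_1,\dots,\alpha_j\in\cP\\ \text{distinct}}}F(\alpha_1,\dots,\alpha_j;\cP)
=\rho^j\int\E F(\alpha_1,\dots,\alpha_j;\cP\cup\{\alpha_1,\dots,\alpha_j\})\,d\alpha_1\cdots d\alpha_j .
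\end{equation}
For square integrable $H$, the Poincar\'e inequality reads
\begin{equation}\label{poinc}
\Var H\le\rho\int\E|H(\cP\cup\{\alpha\})-H(\cP)|^2\,d\alpha .
\end{equation}
Let $I_1$ and $I_2$ be the single and the off-diagonal double integrals with respect to $\cP-\rho\,d\alpha$. They are defined for all $L^2$ kernels, are centred and mutually orthogonal, and satisfy
\begin{equation}\label{iso}
\E|I_1(h)|^2=\rho\int|h|^2,\qquad
\E|I_2(h)|^2=\rho^2\iint h(\alpha,\alpha')\cdot\big(h(\alpha,\alpha')+h(\alpha',\alpha)\big).
\end{equation}
For a.e.\ $\alpha$, adding $\alpha$ to $\cP$ changes them by
\begin{equation}\label{add}
h(\alpha)\qquad\text{and}\qquad I_1(h(\alpha,\cdot))+I_1(h(\cdot,\alpha)),
\end{equation}
respectively. If $h(\alpha,\alpha')$ vanishes for $y$ outside a bounded set, then
\begin{equation}\label{path}
I_2(h)=\sum_{\alpha\in\cP}I_1(h(\alpha,\cdot))(\cP\setminus\{\alpha\})-\rho\int I_1(h(\alpha,\cdot))(\cP)\,d\alpha .
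\end{equation}
For bounded kernels of bounded support, \eqref{add} and \eqref{path} are immediate from the definition. They extend by \eqref{mecke} and \eqref{iso}.
\end{enumerate}

\section{Sketch of the proof}\label{sec:sketch}

\subsection{On the approximate flow (main ideas)}

This subsection is informal and is not used in the proofs.

\begin{itemize}
\item Why do we use the Brinkman kernel?

The Stokes disturbance of a fixed particle decays like $|x|^{-1}$, so a random sum of such disturbances has infinite variance. We add $\rho\Rb$ to the Stokes operator. The centred sum $u_1$ of the disturbances then has variance $O(\rho^{1/2})$. The price is an artificial force $\rho\Rb u_1$ in the fluid.

\item Why do we take exactly two reflections?

The field $u_2$ is the response of the particles to $u_1$. Centring this response produces a force which almost cancels $\rho\Rb u_1$. The velocity left on an isolated particle then has variance $O(\rho)$. There are $\rho$ particles per unit volume, so removing it costs $O(\rho^2)$. Particles in clusters have density $O(\rho^2)$, and a crude bound suffices for them.

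\item Where does the logarithm come from?

It comes from the term $h(\alpha,\alpha')\cdot h(\alpha',\alpha)$ in \eqref{iso}. In the energy of $u_2$, this term is a product of three kernels. Each behaves like $|z|^{-1}$ for $1<|z|<\rho^{-1/2}$.
\end{itemize}

\subsection{Outline of the proof of Theorem \ref{thm}}

\begin{itemize}
\item \textbf{Step 1.} \emph{Derive the equation for $u=e+u_1+u_2$.} It is the Stokes system with force $f$, forces on the particles, and a residual $g$. The residual is the divergence of a flux corrector of size $O(\rho)$ (Proposition \ref{prop:corr}).

\item \textbf{Step 2.} \emph{Compute $\cE=\E|\nabla u|^2-2\E[g\cdot u]$.} This gives the coefficients \eqref{coef} (Proposition \ref{prop:corr}).

\item \textbf{Step 3.} \emph{Correct the boundary values.} We find $w$ with $u-w\in\cH(\cP)$ and $\|\nabla w\|\lesssim\rho$ (Proposition \ref{prop:layer}). We also bound the forces on $Z$, whose particles may be absent from $X$ (Proposition \ref{prop:Z}).

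\item \textbf{Step 4.} \emph{Complete the square in \eqref{defA}.} This gives $f\cdot Af=\cE+O(\rho^2)$.
\end{itemize}

\section{Correctors}\label{sec:corr}

We first define the force exerted by one particle. Outside $\overline B_1$, the field $U^0_Kc$ solves the homogeneous Stokes system. Its pressure $\pi_c$ satisfies $\|\pi_c\|_{L^2(\R^3\setminus\overline B_1)}\lesssim|c|$ by the usual exterior estimate \cite[Section V.1]{Ga}. Extend $\pi_c$ by zero and set
\[
\sigma_Kc:=-\Delta U^0_Kc+\nabla\pi_c,\qquad \bar\sigma:=\int\sigma_K\,\mu(dK).
\]
Thus $\sigma_K$ is a matrix of distributions supported in $\overline B_1$, with $\|\sigma_K\|_{H^{-1}}\lesssim1$. It is measurable in $K$, since $U_K^0c$ is the limit as $t\to\infty$ of the solenoidal minimizers of $\int|\nabla v|^2+t\int_K|v-c|^2$.

Let $G_\rho$ be the Brinkman kernel:
\[
\hat G_\rho(k)=\big(|k|^2I+\rho P_\nu\Rb P_\nu\big)^{-1}P_\nu,\qquad\nu=k/|k| .
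\]
For $\rho=0$ this is the Oseen kernel $G_0(z)=|z|^{-1}O_{z/|z|}$. Put
\[
U_K=G_\rho*\sigma_K,\qquad T_K=\chi*U_K .
\]

Fix a unit vector $e$, let $f=\rho\Rb e$, and define
\begin{equation}\label{defu}
\begin{gathered}
u_1(x)=-I_1\big(U_K(x-y)e\big),\qquad \xi(x)=\chi*u_1(x)=-I_1\big(T_K(x-y)e\big),\\
u_2(x)=I_2\big(U_K(x-y)T_{K'}(y-y')e\big),\qquad u=e+u_1+u_2 .
\end{gathered}
\end{equation}
The velocity seen by a particle $\alpha\in\cP$ is $e_\alpha:=e+\xi(y;\cP\setminus\{\alpha\})$. For $W=\cP$ or $W=Z$, and $v\in\cH$, define
\[
\cD_W(v)=\E\usum_{\alpha\in W}\big\langle\sigma_K(\cdot-y)e_\alpha,v\big\rangle .
\]
Finally, the residual is
\[
g=g_1+g_2,\qquad g_1=\rho(\bar\sigma*\xi-\Rb u_1),\qquad g_2=-\rho\Rb u_2 .
\]

\begin{proposition}[corrector and flux corrector]\label{prop:corr}
We have $u\in\cH$, $\E u=e$, and
\begin{equation}\label{size}
\|\nabla u_1\|^2+\|u_2\|^2+\|\nabla u_2\|^2\lesssim\rho,\qquad\|u_1\|^2+\|\xi\|^2\lesssim\rho^{1/2}.
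\end{equation}
For every $v\in\cH$,
\begin{gather}
\E[\nabla u:\nabla v]=f\cdot\E v+\E[g\cdot v]-\cD_\cP(v),\label{weak}\\
|\E[g\cdot v]|\lesssim\rho\|\nabla v\| .\label{flux}
\end{gather}
Moreover, $\cE:=\|\nabla u\|^2-2\E[g\cdot u]$ satisfies
\begin{equation}\label{energy}
\cE=e\cdot\Big(\rho\Rb-\rho^{3/2}\Psi-\tfrac12(\rho^2\log\rho)\Theta\Big)e+O(\rho^2).
\end{equation}
\end{proposition}

\subsection{Estimates for one particle}

All estimates below are uniform in the shapes.

\begin{lemma}[the force of a particle]\label{lem:sigma}
If $v\in H^1_{\rm loc}(\R^3)^3$ is solenoidal and equals a constant $c'$ a.e.\ on $K$, then
\begin{equation}\label{sigv}
\langle\sigma_Kc,v\rangle=c'\cdot R_Kc .
\end{equation}
Furthermore, there is a linear matrix-valued function $L_K$ with $|L_K(k)|\lesssim|k|$ such that
\begin{equation}\label{sighat}
\begin{gathered}
\hat\sigma_K(k)=R_K+L_K(k)+O(|k|^2)\quad\text{for }|k|\le1,\\
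|\hat\sigma_K(k)|\lesssim1+|k|,\qquad\int|\hat\sigma_K|^2|k|^{-2}\,dk\lesssim1 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By the deterministic Lemma \ref{lem:cut} below, with $j=1$, we may change $v$ outside $B_2$ so that it is solenoidal with compact support. Then $\langle\sigma_Kc,v\rangle=\int\nabla U_K^0c:\nabla v$. The field $v-U^0_Kc'$ is solenoidal and vanishes on $K$, so it is orthogonal to the minimizer $U^0_Kc$. This gives \eqref{sigv}. Taking $v$ constant, we get $\hat\sigma_K(0)=R_K$. The rest of \eqref{sighat} follows from the support of $\sigma_K$ and its $H^{-1}$ bound.
\end{proof}

The matrix $\hat G_\rho(k)$ is real, symmetric and even in $k$. It satisfies
\begin{equation}\label{Ghat}
|\hat G_\rho|\lesssim\frac1{|k|^2+\rho},\qquad|\hat G_0-\hat G_\rho|\lesssim\frac{\rho}{|k|^2(|k|^2+\rho)} .
\end{equation}
We have $U^0_K=G_0*\sigma_K$. The columns of $U_K$ are solenoidal, and
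\begin{equation}\label{brink}
-\Delta U_Kc+\rho\Rb U_Kc+\nabla(\Pi_K\cdot c)=\sigma_Kc,
\end{equation}
where $|\hat\Pi_K|\lesssim|\hat\sigma_K|/|k|$. Hence $\Pi_K\in L^2$. We write
\[
b(v,v')=\int_{\R^3}\nabla v:\nabla v'+\rho\Rb v\cdot v',
\]
and define the symmetric matrix $R_K^\rho$ by $c\cdot R^\rho_Kc=b(U_Kc,U_Kc)$.

\begin{lemma}[screened flow]\label{lem:U}
We have
\begin{gather}
\|\nabla U_K\|_2+\|U_K\|_4+\|T_K\|_4+\|T_K\|_\infty\lesssim1,\label{U1}\\
\|U_K\|_2^2+\|T_K\|_2^2\lesssim\rho^{-1/2},\qquad
\big\||k|^{-1}\hat U_K\big\|_2^2\lesssim\rho^{-3/2},\qquad\|\hat T_K\|_\infty\lesssim\rho^{-1},\label{U2}\\
\|U_K-U_K^0\|_{H^1(B_5)}\lesssim\rho^{1/2},\label{U3}\\
R_K^\rho=R_K-\rho^{1/2}R_K\Gamma R_K+O(\rho).\label{U4}
\end{gather}
\end{lemma}

\begin{proof}
Split the frequencies at $|k|=1$. By \eqref{sighat} and \eqref{Ghat}, the high-frequency part of $U_K$ is $O(1)$ in $H^1\subset L^4$, and its transform is bounded. For $|k|\le1$ we have $|\hat U_K|\lesssim(|k|^2+\rho)^{-1}$. Integration gives the $L^2$ bounds. Since $|k|^{-2}\in L^{4/3}(B_1)$, the Hausdorff--Young inequality gives the $L^4$ bound. The bounds on $T_K=\chi*U_K$ follow. This proves \eqref{U1} and \eqref{U2}.

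The high-frequency part of $U_K-U^0_K$ is $O(\rho)$ in $H^1$. Its low-frequency part is bounded in $W^{1,\infty}$ by $C\int|\hat G_0-\hat G_\rho|\lesssim\rho^{1/2}$. This is \eqref{U3}.

Finally, Plancherel's theorem gives
\[
R_K-R_K^\rho=(2\pi)^{-3}\int\hat\sigma_K^*(\hat G_0-\hat G_\rho)\hat\sigma_K\,dk .
\]
Replacing $\hat\sigma_K$ by $R_K$ changes the integral by $O(\rho)$. Indeed, on $|k|>1$ both integrals are $O(\rho)$. On $|k|\le1$ the terms linear in $L_K$ are odd and integrate to zero, while the other errors are $O(\rho|k|^{-2})$. With $N_\nu=\rho P_\nu\Rb P_\nu$, polar coordinates yield
\[
\int(\hat G_0-\hat G_\rho)\,dk=\int_{\mathbb S^2}\int_0^\infty N_\nu(r^2I+N_\nu)^{-1}\,dr\,d\nu
=\frac\pi2\int_{\mathbb S^2}N_\nu^{1/2}\,d\nu=(2\pi)^3\rho^{1/2}\Gamma .
\]
This proves \eqref{U4}.
\end{proof}

\subsection{Estimate for two particles}

\begin{lemma}[the logarithm]\label{lem:log}
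Write $R=R_K$ and $R'=R_{K'}$. Then
\begin{equation}\label{loop}
\int b\big(U_KT_{K'}(-z)e,\;U_{K'}(\cdot-z)T_K(z)e\big)\,dz
=-\frac{\log\rho}{2}\int_{\mathbb S^2}e\cdot R'O_\nu RO_\nu R'O_\nu Re\,d\nu+O(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{brink}, the integrand is $T_{K'}(-z)e\cdot V(z)T_K(z)e$, where
\[
V(z)=(2\pi)^{-3}\int\hat\sigma_K^*\,\hat G_\rho\,\hat\sigma_{K'}\,e^{-ik\cdot z}\,dk .
\]
On $|k|>1$ the symbol of $V$ is bounded in $L^1\cap L^\infty$, by \eqref{sighat}. On $|k|\le1$ it equals $R\hat G_\rho R'+O(|k|^{-1})$. The Hausdorff--Young inequality and Plancherel's theorem give
\[
\|V\|_4+\|V-RG_\rho R'\|_2\lesssim1 .
\]
In the same way, $\|T_K-G_\rho R\|_2+\|T_{K'}-G_\rho R'\|_2\lesssim1$.

Next, $G_\rho(z)=\rho^{1/2}G_1(\rho^{1/2}z)$. By \eqref{Ghat}, $\hat G_1\in L^2$ and $\hat G_1-\hat G_0\in L^1$. Therefore $G_1=G_0+O(1)$ in $B_1$, and $G_1\in L^2\cap L^\infty$ outside $B_1$. It follows that $G^\sharp:=G_\rho1_{\{|z|>1\}}$ satisfies
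\[
\|G^\sharp\|_4+\|G_\rho-G^\sharp\|_2\lesssim1 .
\]

We now replace $T_{K'}(-\,\cdot)$, $V$ and $T_K$, one at a time, by $G^\sharp R'$, $RG^\sharp R'$ and $G^\sharp R$. By H\"older's inequality with exponents $2,4,4$, each replacement costs $O(1)$. After rescaling, the resulting integral is
\[
\int_{|s|>\rho^{1/2}}e\cdot R'G_1(s)RG_1(s)R'G_1(s)Re\,ds .
\]
The region $|s|>1$ contributes $O(1)$. In $|s|<1$, replacing $G_1$ by $G_0$ changes the integrand by $O(|s|^{-2})$, which is integrable. Since $\int_{\rho^{1/2}}^1dr/r=-\frac12\log\rho$, we obtain \eqref{loop}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:corr}}

The kernels in \eqref{defu} and their $x$-gradients are square integrable. Hence $u_1$ and $u_2$ are centred elements of $\cH$, and their derivatives are obtained by differentiating the kernels. The bounds \eqref{size} follow from \eqref{iso}, \eqref{U1} and \eqref{U2}. For example, $\|u_2\|^2\lesssim\rho^2\rho^{-1/2}\rho^{-1/2}$.

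Adding a particle changes $\xi$ by $O(1)$. Hence \eqref{mecke} shows that $\sum^\circ_{\alpha\in\cP}|e_\alpha|$ is square integrable, and $\cD_W(v)$ is well defined.

\medskip
\textbf{Step 1.} \emph{The equation.} Define a stationary, square integrable pressure by
\[
p(x)=-I_1\big(\Pi_K(x-y)\cdot e\big)+I_2\big(\Pi_K(x-y)\cdot T_{K'}(y-y')e\big).
\]
Apply \eqref{brink} to the kernels, tested against a fixed field in $C_c^\infty$. The resulting kernels have bounded support in $y$, so \eqref{path} applies. We obtain, almost surely in the sense of distributions,
\[
-\Delta u+\rho\Rb(u_1+u_2)+\nabla p=-D+\rho\,\bar\sigma*(e+\xi),\qquad D:=\sum_{\alpha\in\cP}\sigma_K(\cdot-y)e_\alpha .
\]
Since $\bar\sigma*e=\Rb e$, this says that $-\Delta u+\nabla p=f+g-D$.

Choose $\zeta\in C_c^\infty$ whose translates by $\mathbb Z^3$ sum to one. Test the equation with $\zeta v$ and take expectations. The terms containing $\nabla\zeta$ vanish by stationarity, because $\int\nabla\zeta=0$. To treat $D$, sort the centres into unit cubes and translate each cube to $[0,1)^3$. This gives $\E\langle D,\zeta v\rangle=\cD_\cP(v)$, and \eqref{weak} follows.

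\medskip
\textbf{Step 2.} \emph{The flux corrector.} We have $g_1(x)=-I_1(h_K(x-y)e)$, where
\[
\hat h_K=\rho\,(\hat\chi\hat{\bar\sigma}-\Rb)\hat U_K,\qquad|\hat\chi\hat{\bar\sigma}-\Rb|\lesssim\min\{1,|k|\}.
\]
Apply $\nabla\Delta^{-1}$ in $x$ to the kernels of $g_1$ and $g_2$. This gives stationary matrix fields $\Phi_i$ with $\nabla\cdot\Phi_i=g_i$. By \eqref{iso} and \eqref{U2},
\[
\|\Phi_1\|^2\lesssim\rho\cdot\rho^2\cdot\rho^{-1/2},\qquad
\|\Phi_2\|^2\lesssim\rho^2\cdot\rho^2\cdot\rho^{-3/2}\cdot\rho^{-1/2}=\rho^2 .
\]
Since $\E[g\cdot v]=-\E[(\Phi_1+\Phi_2):\nabla v]$, we get \eqref{flux}.

\medskip
\textbf{Step 3.} \emph{The energy.} Let $\Rb^\rho=\int R_K^\rho\,\mu(dK)$, and let $\mathcal L$ be the average of the left-hand side of \eqref{loop} over $K$ and $K'$. By \eqref{iso},
\begin{align*}
\|\nabla u_1\|^2+\rho\E[u_1\cdot\Rb u_1]&=\rho\,e\cdot\Rb^\rho e,\\
\|\nabla u_2\|^2+\rho\E[u_2\cdot\Rb u_2]&=\rho\,\E[\xi\cdot\Rb^\rho\xi]+\rho^2\mathcal L .
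\end{align*}
The two terms in the last line correspond to the two terms in \eqref{iso}, with $z=y'-y$. Using the orthogonality of $I_1$ and $I_2$, we find
\begin{equation}\label{Esplit}
\begin{aligned}
\cE=\rho\,e\cdot\Rb^\rho e+\rho^2\mathcal L
&+\rho\E[u_2\cdot\Rb u_2]+\rho\E[\xi\cdot(\Rb^\rho-\Rb)\xi]\\
&+\rho\E[\xi\cdot\Rb\xi-u_1\cdot\Rb u_1]-2\E[g_1\cdot u_1].
\end{aligned}
\end{equation}
By \eqref{U4} and \eqref{loop}, the first two terms give the right-hand side of \eqref{energy}. We check that the other four are $O(\rho^2)$.

For the third and fourth terms, this follows from \eqref{size} and \eqref{U4}. Since $\chi$ is even, $|\hat\chi^2-1|\lesssim|k|^2$. Hence the fifth term is bounded by $C\rho^2\sup_K\|\nabla U_K\|_2^2$. Finally,
\[
\E[g_1\cdot u_1]=\frac{\rho^2}{(2\pi)^3}\iint(\hat U_Ke)^*(\hat\chi\hat{\bar\sigma}-\Rb)\hat U_Ke\;dk\,\mu(dK).
\]
The region $|k|>1$ contributes $O(1)$ to the integral. For $|k|\le1$ we have
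\[
\hat U_K=\hat G_\rho R_K+O(|k|^{-1}),\qquad\hat\chi\hat{\bar\sigma}-\Rb=\bar L(k)+O(|k|^2),
\]
where $\bar L=\int L_K\,\mu(dK)$ is linear. The integrand is therefore a bounded odd function plus $O(|k|^{-2})$, and its integral is $O(1)$. This proves \eqref{energy}. \qed

\section{Boundary-layer correctors}\label{sec:layer}

The field $u$ still has two defects. It does not vanish on the particles, and it exerts forces on the particles of $Z$, which need not belong to $X$. The next two propositions estimate these defects.

\begin{proposition}[boundary-layer corrector]\label{prop:layer}
There is $w\in\cH$ such that $u-w\in\cH(\cP)$ and $\|\nabla w\|\lesssim\rho$.
\end{proposition}

\begin{proposition}[forces on the exceptional particles]\label{prop:Z}
We have $|\cD_Z(u)|\lesssim\rho^2$, and
\begin{equation}\label{DZ}
|\cD_Z(v)|\lesssim\rho^2|\E v|+\rho\|\nabla v\|\qquad\text{for all }v\in\cH .
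\end{equation}
\end{proposition}

\subsection{Cut-off near a cluster}

The following lemma adapts the cell-by-cell construction of \cite{WXZ}. The cell averages are removed by the standard device of passing them between overlapping cells; cf.\ \cite[Section III.3]{Ga}.

\begin{lemma}[solenoidal cut-off]\label{lem:cut}
Let $y_1,\dots,y_j\in\R^3$ and $\delta(x)=\min_i|x-y_i|$. Let $m\in H^1_{\rm loc}(\R^3)^3$ be solenoidal. Then there is a solenoidal $w\in H_0^1(\{\delta<5\})^3$ such that
\[
w=m\quad\text{on }\{\delta<2\},\qquad\|w\|_{H^1}^2\lesssim j^2\|m\|_{H^1(\{\delta<5\})}^2 .
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the indicator of $\{\delta<7/2\}$, mollified at radius $1/2$. Its derivatives are bounded independently of the $y_i$. It equals $1$ on $\{\delta\le3\}$ and $0$ on $\{\delta\ge4\}$. We must remove the divergence $h:=\nabla\psi\cdot m$ of $\psi m$.

Consider the open cubes $Q$ of side $1/2$ centred on $\frac14\mathbb Z^3$, with a subordinate partition of unity $\zeta_Q$. Keep those which meet $\operatorname{supp}\nabla\psi$. There are $O(j)$ of them, and they lie in $\{2<\delta<5\}$. Join two cubes if they intersect.

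Take a component of this graph, and let $\mathcal O$ be the union of its cubes. The sets $\mathcal O$ are open and disjoint, and they cover $\operatorname{supp}\nabla\psi$. Hence $1_{\mathcal O}\nabla\psi$ is smooth, compactly supported and curl-free. It is therefore the gradient of a function in $C_c^\infty(\R^3)$. Since $m$ is solenoidal,
\begin{equation}\label{zero}
\int_{\mathcal O}h=0 .
\end{equation}

Choose a rooted spanning tree of the component. Let $t_Q$ be the sum of $\int\zeta_{Q'}h$ over $Q'=Q$ and all descendants $Q'$ of $Q$. By \eqref{zero}, $t_Q=0$ at the root. For any other cube, let $\theta_Q$ be the indicator of its intersection with its parent, normalized to have integral one. At the root put $\theta_Q=0$. Set
\[
h_Q=\zeta_Qh-t_Q\theta_Q+\sum_{Q'\text{ child of }Q}t_{Q'}\theta_{Q'} .
\]
Then $h_Q$ vanishes outside $Q$ and has mean zero. Summing over all components gives $\sum_Qh_Q=h$.

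Each cube has at most $26$ children, and $|\theta_Q|\le64$. Also $|t_Q|\le\|h\|_1\lesssim j^{1/2}\|h\|_2$. Hence
\[
\sum_Q\|h_Q\|_2^2\lesssim j^2\|h\|_2^2 .
\]
Bogovskii's operator on a cube \cite[Theorem III.3.1]{Ga} gives $w_Q\in H^1_0(Q)^3$ with $\nabla\cdot w_Q=h_Q$ and $\|w_Q\|_{H^1}\lesssim\|h_Q\|_2$. The cubes have bounded overlap, so $w=\psi m-\sum_Qw_Q$ has the required properties.
\end{proof}

In what follows we anchor the grid at the barycentre of the $y_i$ and choose the trees by a lexicographic rule. The construction is then measurable and commutes with translations.

\subsection{Proof of Proposition \ref{prop:layer}}

For $\alpha\in\cP$ define
\[
m_\alpha=u-\big(I-U_K^0(\cdot-y)\big)e_\alpha .
\]
This field is solenoidal in $\R^3$ and equals $u$ a.e.\ on $y+K$.

\begin{lemma}[local estimates]\label{lem:loc}
For every $x$ and almost every $\alpha_1,\dots,\alpha_j$,
\begin{equation}\label{mom}
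\E\Big[\big(\|u\|^2_{H^1(B(x,5))}+|\xi(x)|^2\big)(\cP\cup\{\alpha_1,\dots,\alpha_j\})\Big]\lesssim(1+j)^4 .
\end{equation}
Moreover,
\begin{equation}\label{mis}
\E\usum_{\alpha\in\cP}\|m_\alpha\|^2_{H^1(B(y,5))}\lesssim\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta_\alpha(x)=I_1\big(U_{K'}(x-y')T_K(y'-y)e\big)$, where the integration variable is $\alpha'$. By \eqref{iso} and \eqref{U1},
\begin{equation}\label{eta}
\E\big(|\eta_\alpha(x)|^2+|\nabla\eta_\alpha(x)|^2\big)
\lesssim\rho\sup_{K'}\big(\|U_{K'}\|_4^2\|T_K\|_4^2+\|\nabla U_{K'}\|_2^2\|T_K\|_\infty^2\big)\lesssim\rho .
\end{equation}
By \eqref{add}, adding $\alpha_1,\dots,\alpha_j$ changes $u$ by
\[
\sum_i\big[\eta_{\alpha_i}-U_{K_i}(\cdot-y_i)(e+\xi(y_i))\big]+\sum_{i\ne l}U_{K_i}(\cdot-y_i)T_{K_l}(y_i-y_l)e .
\]
It changes $\xi$ by $-\sum_iT_{K_i}(\cdot-y_i)e$. Now \eqref{mom} follows from \eqref{size}, \eqref{U1} and \eqref{eta}.

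The case $j=1$ gives
\[
m_\alpha(\cP\cup\{\alpha\})=\big(u_1-\xi(y)\big)+u_2+(U_K^0-U_K)(\cdot-y)\big(e+\xi(y)\big)+\eta_\alpha,
\]
where the right-hand side is evaluated at $\cP$. Each of the four terms has mean square $O(\rho)$ in $H^1(B(y,5))$. For the first we use Poincar\'e's inequality on the ball and \eqref{size}. For the others we use \eqref{size}, \eqref{U3} and \eqref{eta}. Mecke's formula then gives \eqref{mis}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layer}]
Join two particles of $\cP$ if their centres are at distance less than $10$, and call the connected components \emph{clusters}. There are $j^{j-2}$ trees on $j$ labelled vertices. Hence, for fixed $y_1$ and $j\ge2$,
\begin{equation}\label{trees}
\frac{\rho^{j-1}}{(j-1)!}\int1_{\{y_1,\dots,y_j\text{ connected}\}}\,dy_2\cdots dy_j
\le\frac{j^{j-2}(\rho|B_{10}|)^{j-1}}{(j-1)!}\le(C\rho)^{j-1}.
\end{equation}
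By \eqref{mecke}, all clusters are therefore finite almost surely.

Apply Lemma \ref{lem:cut} to each cluster $\mathcal C$. Take $m=m_\alpha$ if $\mathcal C=\{\alpha\}$, and $m=u$ otherwise. The resulting fields $w_{\mathcal C}$ live on disjoint sets. Their sum $w$ is stationary and solenoidal, and it equals $u$ a.e.\ on $S(\cP)$.

Let $j_\alpha$ be the size of the cluster of $\alpha$. Distribute the energy of each $w_{\mathcal C}$ among the particles of $\mathcal C$. By stationarity,
\[
\|w\|^2+\|\nabla w\|^2\lesssim\E\usum_{\alpha\in\cP}\|m_\alpha\|^2_{H^1(B(y,5))}
+\E\usum_{\alpha\in\cP}1_{\{j_\alpha\ge2\}}\,j_\alpha^2\,\|u\|^2_{H^1(B(y,5))}.
\]
The first term is $O(\rho^2)$ by \eqref{mis}. In the second, bound $1_{\{j_\alpha\ge2\}}j_\alpha^2$ by the sum of $(\#\mathcal S)^2$ over all connected sets $\mathcal S\subset\cP$ with $\alpha\in\mathcal S$ and $\#\mathcal S\ge2$. Then \eqref{mecke}, \eqref{mom} and \eqref{trees} bound this term by
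\[
C\rho\sum_{j\ge2}j^6(C\rho)^{j-1}\lesssim\rho^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:Z}}

\textbf{Step 1.} \emph{Moments.} We have
\begin{equation}\label{indZ}
1_Z(\alpha)\le1_{\{\alpha\text{ flagged}\}}+\#\{\alpha'\in\cP\setminus\{\alpha\}:|y'-y|\le M\}.
\end{equation}
The fields $u$ and $\xi$ do not depend on the flags. Hence \eqref{mecke} and \eqref{mom} give
\begin{equation}\label{Zmom}
\E\usum_{\alpha\in Z}\big(1+|e_\alpha|^2+\|u\|^2_{H^1(B(y,5))}\big)\lesssim\rho^2,\qquad
\E\Big(\usum_{\alpha\in Z}|e_\alpha|\Big)^2\lesssim\rho^2 .
\end{equation}
In the second estimate, the off-diagonal terms are bounded by the sum over all pairs of $\cP$ in the unit cube. The first estimate implies $|\cD_Z(u)|\lesssim\rho^2$.

\medskip
\textbf{Step 2.} \emph{Reduction to a variance bound.} By \eqref{sigv} for constant fields and Poincar\'e's inequality on a ball,
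\[
\langle\sigma_K(\cdot-y)e_\alpha,v\rangle=R_Ke_\alpha\cdot(\chi*v)(y)+O\big(|e_\alpha|\,\|\nabla v\|_{L^2(B(y,2))}\big).
\]
Put $F=\sum_{\alpha\in Z}\chi(\cdot-y)R_Ke_\alpha$. Stationarity and \eqref{Zmom} yield
\begin{equation}\label{Fred}
\cD_Z(v)=\E[F\cdot v]+O(\rho\|\nabla v\|),\qquad|\E F|+\|F\|^2\lesssim\rho^2 .
\end{equation}
We claim that, for every $\vartheta\in C_c^\infty(\R^3;\mathbb C)$,
\begin{equation}\label{var}
\Var H\lesssim\rho^2\|\vartheta\|_2^2,\qquad H:=\sum_{\alpha\in Z}\vartheta(y)R_Ke_\alpha .
\end{equation}
Assume this for the moment, and let $\lambda$ be the spectral measure of $F-\E F$. Applying \eqref{var} to $\chi*\vartheta$ shows that $\lambda(dk)\lesssim\rho^2\,dk$. By \eqref{Fred}, the total mass of $\lambda$ is also $O(\rho^2)$. Since $|k|^{-2}$ is locally integrable in $\R^3$, the spectral theorem for the translation group gives
\[
|\E[(F-\E F)\cdot v]|\le\Big(\int|k|^{-2}\lambda(dk)\Big)^{1/2}\|\nabla v\|\lesssim\rho\|\nabla v\| .
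\]
Together with \eqref{Fred}, this proves \eqref{DZ}.

\medskip
\textbf{Step 3.} \emph{Proof of \eqref{var}.} Add a particle $\alpha'$ to $\cP$. Each $e_\alpha$ changes by $-T_{K'}(y-y')e$. The set $Z$ can only grow, and it gains at most $\alpha'$ and the particles within distance $M$ of $y'$. Thus $H$ changes by $H_1+H_2$, where
\begin{align*}
|H_1|&\lesssim1_{\{\alpha'\in Z(\cP\cup\{\alpha'\})\}}|\vartheta(y')|\big(1+|\xi(y')|\big)
+\sum_{\alpha\in\cP,\ |y-y'|\le M}|\vartheta(y)|(1+|e_\alpha|),\\
H_2&=-\sum_{\alpha\in Z(\cP)}\vartheta(y)R_KT_{K'}(y-y')e .
\end{align*}
Average over $\cP$ and the flag of $\alpha'$. By \eqref{indZ}, \eqref{mecke} and \eqref{mom},
\[
\E|H_1|^2\lesssim\rho|\vartheta(y')|^2+\rho\int_{B(y',M)}|\vartheta|^2 .
\]
Therefore $\rho\int\E|H_1|^2\,d\alpha'\lesssim\rho^2\|\vartheta\|_2^2$.

For $H_2$, put $N(k)=\sum_{\alpha\in Z}\vartheta(y)e^{ik\cdot y}R_K$. Adding a particle changes $N(k)$ only by a term of the type $H_1$. Hence \eqref{poinc} gives $\Var N(k)\lesssim\rho^2\|\vartheta\|_2^2$. By stationarity and \eqref{Zmom}, $|\E N(k)|\lesssim\rho^2|\hat\vartheta(-k)|$. Plancherel's theorem in $y'$ and \eqref{U2} now give
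\begin{align*}
\rho\int\E|H_2|^2\,d\alpha'&\lesssim\rho\sup_{K'}\int\E|N(k)|^2\,|\hat T_{K'}(k)|^2\,dk\\
&\lesssim\rho\big(\rho^2\rho^{-1/2}+\rho^4\rho^{-2}\big)\|\vartheta\|_2^2\lesssim\rho^2\|\vartheta\|_2^2 .
\end{align*}
Thus \eqref{var} follows from \eqref{poinc}. \qed

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

Recall that $f=\rho\Rb e$ with $|e|=1$. Using \eqref{weak} to eliminate $f\cdot\E v$, we obtain
\begin{equation}\label{square}
J_f(v)=\cE-\|\nabla(v-u)\|^2-2\E[g\cdot(v-u)]+2\cD_\cP(v)\qquad\text{for all }v\in\cH .
\end{equation}
By \eqref{sigv} with $c'=0$, a particle on which $v$ vanishes does not contribute to $\cD_\cP(v)$.

\subsection{Lower bound on the permeability}

Let $v=u-w$, with $w$ from Proposition \ref{prop:layer}. Then $v\in\cH(\cP)\subset\cH(X)$ and $\cD_\cP(v)=0$. By \eqref{square} and \eqref{flux},
\begin{equation}\label{lower}
J_f(v)\ge\cE-\|\nabla w\|^2-C\rho\|\nabla w\|\ge\cE-C\rho^2 .
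\end{equation}

\subsection{Upper bound on the permeability}

Let $v\in\cH(X)$. Since $X\supset\cP\setminus Z$, we have $\cD_\cP(v)=\cD_Z(v)$. By \eqref{weak}, \eqref{size}, \eqref{flux} and \eqref{DZ},
\[
\rho\,|\Rb e\cdot\E v|\lesssim\rho^{1/2}\|\nabla v\|+\rho^2|\E v| .
\]
This holds for every unit vector $e$. Taking $e$ parallel to $\E v$ gives
\begin{equation}\label{apriori}
|\E v|\lesssim\rho^{-1/2}\|\nabla v\| .
\end{equation}
In particular, $A$ is finite.

Fix $e$ again. In \eqref{defA} it suffices to consider fields with $J_f(v)\ge0$. These satisfy $\|\nabla v\|^2\lesssim\rho|\E v|$, so $|\E v|\lesssim1$ by \eqref{apriori}. Proposition \ref{prop:Z} then gives
\[
|\cD_Z(v)|\le|\cD_Z(u)|+|\cD_Z(v-u)|\lesssim\rho^2+\rho\|\nabla(v-u)\| .
\]
Inserting this and \eqref{flux} into \eqref{square}, we find
\begin{equation}\label{upper}
J_f(v)\le\cE-\|\nabla(v-u)\|^2+C\rho\|\nabla(v-u)\|+C\rho^2\le\cE+C\rho^2 .
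\end{equation}

\subsection{Conclusion}

By \eqref{lower} and \eqref{upper}, $f\cdot Af=\cE+O(\rho^2)$ for every unit vector $e$. Write $\Lambda=\rho\Rb$. All the matrices involved are symmetric, so \eqref{energy} gives
\[
\Lambda A\Lambda=\Lambda-\Xi,\qquad\Xi=\rho^{3/2}\Psi+\tfrac12(\rho^2\log\rho)\Theta+O(\rho^2).
\]
Here $|\Lambda^{-1}|\lesssim\rho^{-1}$ and $|\Xi|\lesssim\rho^{3/2}$. Thus $A$ is positive definite, and
\[
A^{-1}=\Lambda(\Lambda-\Xi)^{-1}\Lambda=\Lambda+\Xi+O(\rho^{-1}|\Xi|^2)=\Lambda+\Xi+O(\rho^2).
\]
This is \eqref{main}. Since $n=\rho+O(\rho^2)$, replacing $\rho$ by $n$ changes the expansion by $O(\rho^2)$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For unit spheres, $R_K=\Rb=6\pi I$. We have $\int_{\mathbb S^2}P_\nu\,d\nu=\frac{8\pi}3I$ and $O_\nu^3=(8\pi)^{-3}(I+7\nu\otimes\nu)$. Hence
\[
\Gamma=(6\pi)^{-1/2}I,\qquad\Psi=(6\pi)^{3/2}I,\qquad
\Theta=\frac{(6\pi)^4}{(8\pi)^3}\cdot\frac{40\pi}{3}\,I=\frac{135\pi^2}{4}I .
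\]
Theorem \ref{thm} becomes
\[
\frac1{6\pi n}A^{-1}=\Big(1+(6\pi n)^{1/2}+\frac{45\pi}{16}\,n\log n\Big)I+O(n).
\]
Substituting $\pi n=3\phi/4$ gives \eqref{BCHH}. The Poisson bed satisfies (H) trivially, and equilibrium hard spheres satisfy it by Lemma \ref{lem:gibbs}.
\end{proof}

\section{Appendix}\label{sec:app}

Mat\'ern's hard-core beds and random sequential adsorption are obtained from $\cP$ by deleting some of the particles which overlap another one. They keep every particle with no other centre within distance $2$. Hence they satisfy (H) with $q=0$ and $M=2$. The flags are needed only for the equilibrium model.

\begin{lemma}[equilibrium beds]\label{lem:gibbs}
For small $\rho$, the hard-core Gibbs bed with activity $\rho\,dy\,\mu(dK)$ satisfies {\rm(H)} with $M=|B_2|=32\pi/3$.
\end{lemma}

\begin{proof}
We recall the construction of Ferrari, Fern\'andez and Garcia \cite{FFG}. Candidate particles are born at times $s\in\R$ according to a Poisson process of intensity $\rho\,d\alpha\,ds$. They live for independent exponential times of mean one. A candidate is accepted if, at its birth, it overlaps no living accepted candidate. For small $\rho$ this rule is almost surely well defined, and the accepted candidates alive at time $0$ form the unique hard-core Gibbs bed $X$.

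Let $\cP$ be the set of all candidates alive at time $0$. It is a Poisson process of intensity $\rho\,d\alpha$, and $X\subset\cP$. Call $\alpha\in\cP$ isolated if no other centre of $\cP$ lies within distance $4$. Flag an isolated particle $\alpha$ if some other candidate with centre in $\overline B(y,2)$ was alive at its birth. An isolated particle without a flag is certainly accepted.

A candidate which causes a flag has died before time $0$. Such candidates form a Poisson process independent of $\cP$ and of its birth times. Given $\cP$, those birth times are independent and identically distributed. Moreover, the balls $\overline B(y,2)$ of the isolated particles are disjoint. Hence, given $\cP$, their flags are independent with a common probability $q\le\rho|B_2|$.

Flag the other particles independently with the same probability $q$. Since $M\ge4$, we obtain $\cP\setminus Z\subset X$.
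\end{proof}

\end{document}
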